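\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\E}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Gauss Maps Omitting Four Points]{Embedded Minimal Surfaces whose Gauss Map Omits Four Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete embedded minimal surface in $\R^3$ whose Gauss map omits four points is a plane or one of Scherk's singly or doubly periodic surfaces. We assume no properness, no symmetry, and no bound on the curvature or the topology. This confirms the first assertion of the Four Point Conjecture of Meeks, P\'erez and Ros.
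\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma\subset\R^3$ be a connected, complete, oriented minimal surface that is not a plane, and let $G:\Sigma\to\Sp$ be its Gauss map. Osserman \cite{Os} proved that the set omitted by $G$ has empty interior, Xavier \cite{Xa} that it has at most six points, and Fujimoto \cite{Fu} that it has at most four. For immersed surfaces the last bound is sharp and is far from rigid. Any four points are omitted by an example of Voss \cite{Vo}, and in fact by an infinite-dimensional family of examples -- see Appendix \ref{ExampleApp}.

Embedded examples are much scarcer. The only known ones are Scherk's singly and doubly periodic surfaces, each of which omits two pairs of antipodal points. The Four Point Conjecture of Meeks, P\'erez and Ros, recorded in \cite{MP1,MP2}, begins by predicting a positive answer to the following question.

\begin{quote}
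Must a complete, embedded, non-flat minimal surface whose Gauss map omits four points be one of Scherk's surfaces?
\end{quote}

Scherk's surfaces have been characterized in several ways. Meeks and Rosenberg \cite{MR1,MR2}, Lazard-Holly and Meeks \cite{LM}, and P\'erez and Traizet \cite{PT} did so among properly embedded periodic surfaces, in terms of the topology and the ends of the quotient. Meeks and Wolf \cite{MW} characterized the singly periodic ones by their area growth, given an infinite symmetry group. All of these results assume symmetry. The classification theory for surfaces of finite genus needs no symmetry, but it does not apply, as Scherk's surfaces have infinite genus. To our knowledge the question has remained open even for proper surfaces of bounded curvature.

We answer it in full generality. Here \emph{embedded} means injectively immersed.

\begin{thm}\label{MainThm}
Let $\Sigma\subset\R^3$ be a connected, complete, oriented, embedded minimal surface that is not a plane. If the Gauss map of $\Sigma$ omits four points, then $\Sigma$ is a singly or doubly periodic Scherk surface.
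\end{thm}

The proof adapts an idea of Bernstein and Tinaglia \cite{BT}. In their study of limits of embedded minimal disks, they observed that the lifts of a loop to nearby embedded sheets are ordered by height, and that this forces commutators to have closed lifts. We lift loops through the Gauss map. Where $\Sigma$ resembles a Scherk surface, the ordering forces the loops of that surface, and in particular all commutators, to have closed lifts. Integrating the Weierstrass forms over these lifts gives linear equations which prevent the scale of $\Sigma$ from drifting. The scale can then only change abruptly, and we show that abrupt changes produce a divergent path of finite length.

Several other ingredients have precedents. The scale is measured by a holomorphic function $f$ of a kind that appears in \cite{Xa,Fu}. In \cite{BT} lifts are closed by counting sheets. Our limits are unstable, so we can instead use the standard argument that ordered sheets produce a positive Jacobi field -- see, for instance, \cite{MPR}. The Liouville property of abelian covers, which we reprove in the form needed, goes back to Lyons and Sullivan \cite{LS}. Lemma \ref{ThinLem} uses the Hopf lemma as in \cite{AC}.

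Fujimoto \cite{Fu} also proved a curvature estimate for minimal surfaces whose Gauss map omits five points. For embedded surfaces, four points almost always suffice.

\begin{thm}\label{CurvThm}
Let $a_1,\dots,a_4\in\Sp$ be distinct points that do not form two antipodal pairs. There is a constant $C$ such that every oriented embedded minimal surface $\Sigma\subset \R^3$, complete or not, whose Gauss map omits these points satisfies
\[
|A_\Sigma|(p)\le \frac{C}{d_\Sigma(p)}\qquad\text{for all }p\in\Sigma .
\]
Here $d_\Sigma(p)$ is the infimum of the lengths of divergent paths starting at $p$.
\end{thm}

Scherk's surfaces show that the hypothesis on the points is needed in Theorem \ref{CurvThm}. In Appendix \ref{ExampleApp} we recall an embedded surface which omits exactly three points, so Theorem \ref{MainThm} is also sharp. The Four Point Conjecture goes on to list the embedded surfaces that omit exactly three or exactly two points. We do not address those assertions.

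\section{Notation}
Fix distinct points $a_1,\dots,a_4\in\Sp$ and put $V=\Sp\setminus\{a_1,\dots,a_4\}$. Let $\wt V$ be the universal cover of $V$, with deck group $\Gamma\cong\pi_1(V)$, and let $\gamma_j\in\Gamma$ be a positively oriented loop around $a_j$. Functions and forms keep their names when they are pulled back. The letters $C$ and $c$ denote positive constants, which may change from line to line and depend only on the four points unless we say otherwise.

Let $w$ be a stereographic coordinate in which the $a_j$ are finite. If the points form two antipodal pairs, we rotate and relabel so that
\begin{equation}\label{Normalization}
a_j=e^{i\varphi_j},\qquad(\varphi_1,\dots,\varphi_4)=(\theta,\pi-\theta,\pi+\theta,-\theta),\qquad 0<\theta<\tfrac\pi2 .
\end{equation}
The vector-valued form
\[
\Phi=\big(1-w^2,\ i(1+w^2),\ 2w\big)\frac{dw}{\prod_j(w-a_j)}
\]
is holomorphic and nowhere zero on $V$, with a simple pole at each $a_j$. For a complex number $H\neq0$, the map
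\[
X_H=\re\int H\Phi:\ \wt V\to\R^3
\]
is a complete minimal immersion. Define homomorphisms $P,F:\Gamma\to\R^3$ by
\[
P(\gamma)+iF(\gamma)=\oint_\gamma H\Phi,
\]
and write $P_j=P(\gamma_j)$ and $F_j=F(\gamma_j)$. Then $X_H\circ\gamma=X_H+P(\gamma)$ and $\sum P_j=\sum F_j=0$. When \eqref{Normalization} holds, a residue computation gives
\begin{equation}\label{Periods}
\oint_{\gamma_j}\Phi=(-1)^{j+1}\frac{\pi}{\sin2\theta}\,\big(-i\sin\varphi_j,\ i\cos\varphi_j,\ 1\big).
\end{equation}
In that case $X_H$ covers a singly periodic Scherk surface if $H$ is real, and a doubly periodic Scherk surface if $H$ is imaginary -- see \cite{Ka}.

Let $w_j$ be a stereographic coordinate centered at $a_j$, and fix $r_0<1$ so that the caps $\{|w_j|\le r_0\}$ are disjoint. The \emph{depth} is the function $u$ on $V$ which equals $\log(r_0/|w_j|)$ on the $j$-th cap and vanishes elsewhere. Points of depth zero are \emph{thick}. They form a compact set $V_0$, whose preimage in $\wt V$ we call $\wt V_0$. Each component of $\wt V\setminus\wt V_0$ is an upper half-plane in the holomorphic coordinate
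\[
\zeta=-i\log(w_j/r_0)=s+iu .
\]
Fix a conformal metric $\sigma$ on $V$ which equals $|d\zeta|$ on the caps. It is complete, and $c\le|\Phi|_\sigma\le C$.

Now let $X:M\to\R^3$ be an oriented minimal immersion whose Gauss map $G$ takes values in $V$. The forms $G^*\Phi$ and $2\partial X$ are proportional and the second has no zeros. Hence there is a holomorphic function $f$ on $M$ with
\[
G^*\Phi=f\cdot2\partial X .
\]
We have
\begin{equation}\label{fCompare}
c|f|\le|dG|_\sigma\le C|f|\qquad\text{and}\qquad|A|\le C|f| .
\end{equation}
Replacing $X$ by $\lambda X$ replaces $f$ by $f/\lambda$. We pull the depth back to $M$ by $G$; it is harmonic where it is positive. Distances and balls $B_r(p)$ in $M$ are intrinsic.

\section{Weakly Embedded Surfaces}
We need a form of embeddedness that survives passage to covers and limits.

\begin{defn}
An immersion $X:M\to\R^3$ is \emph{weakly embedded} if, whenever $X(p)=X(q)$, the germs of $X$ at $p$ and at $q$ parametrize the same surface germ. Let $\E$ be the set of complete, simply connected, oriented, weakly embedded minimal immersions whose Gauss map takes values in $V$.
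\end{defn}

The pull-back of an injective immersion to a cover is weakly embedded. A \emph{sheet} of $X$ is a map $X\circ\iota$, where $\iota$ is a local diffeomorphism from a connected surface into $M$.

\begin{lem}\label{OrderLem}
Two sheets of a weakly embedded immersion never meet transversely. Suppose that they are graphs over the same planar domain, with difference $v$, or that one is the normal graph of a function $v$ over the other. Then $v$ vanishes either identically or nowhere.
\end{lem}
\begin{proof}
The first claim is immediate. For the second, the zero set of $v$ is closed, and the definition shows that it is open.
\end{proof}

\begin{prop}\label{CompactProp}
Let $X_n:M_n\to\R^3$ belong to $\E$ and let $p_n\in M_n$ have bounded depth. Suppose that $|f_n|\le K$ on $B_{\rho_n}(p_n)$, where $\rho_n\to\infty$. Then a subsequence, based at $p_n$ and suitably translated, converges smoothly to an element of $\E$. The functions $f_n$ converge to the function $f$ of the limit.
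\end{prop}
\begin{proof}
By \eqref{fCompare}, the second fundamental forms are uniformly bounded on these balls. The Gauss curvature is non-positive, so we may pull back by the exponential maps and extract a complete, simply connected limit. The Gauss maps are uniformly Lipschitz into the complete surface $(V,\sigma)$. Hence the Gauss map of the limit takes values in $V$, and $f_n\to f$.

Suppose that two small sheets of the limit meet. They cannot do so transversely, since the approximating sheets would as well. So they are graphs over a common disk. By Lemma \ref{OrderLem} one lies weakly above the other, and by the strong maximum principle they coincide.
\end{proof}

The next lemma controls $f$ by its values at thick points. It does not use embeddedness.

\begin{lem}\label{ThinLem}
Let $X\in\E$ be non-flat and let $u(p)>0$. There are a number $d>0$, a holomorphic map $\psi:\{|\xi|<d\}\to\{u>0\}$ with $\psi(0)=p$, and a thick point $q$, such that:
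\begin{enumerate}
\item $|d\xi|\le\psi^*ds\le2|d\xi|$, and every path from $p$ of length less than $d$ has a lift under $\psi$ starting at $0$;
\item $\dist(p,q)\le2d$;
\item $u(p)\le3u(p')$ whenever $\dist(p,p')\le d/2$;
\item $|f(p)|\le Cu(p)/d$ and $u(p)/d\le C|f(q)|$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $G(p)$ lies in the $j$-th cap. In a rotated frame we have $2\partial X=(1-w_j^2,\,i(1+w_j^2),\,2w_j)\,\eta$ near the preimage of that cap. Here $\eta$ is a holomorphic form without zeros, and $ds=(1+|w_j|^2)|\eta|$. Let $\psi$ be the inverse of $\xi=\int_p\eta$, continued to the largest disk $\{|\xi|<d\}$ on which $u\circ\psi>0$. This gives (1).

The function $u\circ\psi$ is positive, harmonic and non-constant, so $d<\infty$. By completeness, $\psi$ extends holomorphically past the boundary circle. By maximality, it maps some point of that circle to a thick point $q$, which gives (2).

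Harnack's inequality gives $|\nabla(u\circ\psi)|(0)\le2u(p)/d$ and
\[
u\circ\psi(\xi)\ge u(p)\,\frac{d-|\xi|}{d+|\xi|}.
\]
This proves (3). It also shows that the inward derivative of $u\circ\psi$ at the point mapped to $q$ is at least $u(p)/(2d)$. Now (4) follows from \eqref{fCompare}.
\end{proof}

\section{Closed Lifts}
We first use the ordering of sheets to identify the elements of $\E$ for which $f$ is constant.

\begin{prop}\label{ConstProp}
If $X\in\E$ and $f\equiv1/H$ is a non-zero constant, then the points $a_j$ form two antipodal pairs, $H$ is real or imaginary, and $X$ covers a Scherk surface.
\end{prop}
\begin{proof}
The Gauss map is a local isometry from the complete surface $M$ to $V$, equipped with a multiple of the metric $|\Phi|$. So it is a covering, and we may take $X=X_H$. Let $\Lambda=P(\Gamma)$. Every translate of a sheet by an element of $\Lambda$ is again a sheet.

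Consider a half-plane of $\wt V$ over the $j$-th cap. In the rotated frame,
\[
H\Phi=\big(1-w_j^2,\ i(1+w_j^2),\ 2w_j\big)\Big(\frac{b}{w_j}+O(1)\Big)dw_j,\qquad b\neq0 .
\]
Put $z=x_1-ix_2$ in this frame. Integrating, $z=z_0+b\log w_j+O(|w_j|)$ and $x_3=h_0+2\re(bw_j)+O(|w_j|^2)$. At large depth the image is therefore the graph of
\begin{equation}\label{WingEq}
h_0+2\re\big(b\,e^{(z-z_0)/b}\big)+O\big(|e^{2z/b}|\big)
\end{equation}
over a half-plane perpendicular to $a_j$. We call this sheet the $j$-th \emph{wing}. In the coordinate $z$ we have $P_j=2\pi ib$ and $F_j=2\pi b$. Thus the edge of the wing is parallel to $P_j$, the wing extends in the direction $-F_j$, and $F_j=\pm a_j\times P_j\ne0$ with a sign independent of $j$.

We claim that
\begin{equation}\label{WingClaim}
T\in\Lambda\ \text{ and }\ T\perp a_j\quad\Longrightarrow\quad T\in\Z P_j .
\end{equation}
Indeed, the wing and its translate by $T$ are graphs over a common half-plane. By \eqref{WingEq}, their difference changes sign unless $e^{T/b}=1$. So \eqref{WingClaim} follows from Lemma \ref{OrderLem}.

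We now consider the linear span of $\Lambda$. Suppose that it is $\R^3$. Since the $a_j$ are distinct, some two wings are not parallel. They contain arbitrarily large, nearly flat disks. A translation in $\Lambda$ brings the centers of these disks within a fixed distance of each other. The disks then meet transversely, contradicting Lemma \ref{OrderLem}.

Suppose that the span is a plane $\Pi$. By \eqref{WingClaim}, no wing is parallel to $\Pi$, so each wing goes to infinity on one side of $\Pi$. Two wings on the same side must be parallel. Otherwise the previous argument applies to disks centered at the same large distance from $\Pi$. Hence there are two wings on each side, and after relabelling $a_3=-a_1$ and $a_4=-a_2$. Then $P_1,P_3$ lie on the line $\Pi\cap a_1^\perp$ and $P_2,P_4$ lie on the line $\Pi\cap a_2^\perp$. These lines span $\Pi$, so $\sum P_j=0$ gives $P_3=-P_1$ and $P_4=-P_2$. It follows that $F_3=F_1$ and $F_4=F_2$, and so $F_2=-F_1$. Thus every $F_j$ is perpendicular to all four points.

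Suppose finally that the span is a line. Then every $P_j$ is perpendicular to all four points, and \eqref{WingClaim} gives $P_i=\pm P_j$ for all $i,j$. The $F_j$ are four coplanar vectors of equal length with sum zero. So after relabelling, $F_3=-F_1$ and $F_4=-F_2$. If $P_3=-P_1$, then $a_3=a_1$, which is false. Hence $P_3=P_1$ and $a_3=-a_1$. In the same way $a_4=-a_2$.

In both of the remaining cases the points form two antipodal pairs, so \eqref{Normalization} is in force. Either all the $F_j$ or all the $P_j$ are vertical. By \eqref{Periods}, $H$ is imaginary or real.
\end{proof}

Next we show that loops on a Scherk surface have closed lifts to nearby weakly embedded surfaces. Let $N=\ker P$. Note that $N$ contains every commutator.

\begin{prop}\label{ClosedLiftProp}
Let $\Omega_n$ be domains exhausting $\wt V$, and let $Y_n=\re\int H_n\Phi:\Omega_n\to\R^3$ be sheets of elements of $\E$. Suppose that the holomorphic functions $H_n$ converge locally uniformly to a constant $H\neq0$, and let $\gamma\in N$. Then, on any given compact set, $Y_n\circ\gamma=Y_n$ for all large $n$.
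\end{prop}
\begin{proof}
By Theorem \ref{StableThm}, there is a smooth compact connected domain $D$, containing the given set, on which $X_H$ is unstable. Since $P(\gamma)=0$, both $Y_n$ and $Y_n\circ\gamma$ converge smoothly to $X_H$ after the same translation. So, on a fixed connected neighborhood of $D$ and after a reparametrization close to the identity, the second sheet is the normal graph of a function $v_n\to0$ over the first.

By Lemma \ref{OrderLem}, either $v_n\equiv0$ or $v_n$ has no zeros. The $v_n$ solve linear elliptic equations which converge to the Jacobi equation of $X_H$. Suppose that infinitely many of them have no zeros. Normalize $|v_n|$ at a point and apply Harnack's inequality. This gives a positive Jacobi field on a neighborhood of $D$, contradicting instability.

Hence $v_n\equiv0$ for large $n$. For $z\in D$ we then have $Y_n(\gamma z)=Y_n(z')$, with $z'$ close to $z$ and with equal normals. The Gauss map of $Y_n$ is the covering projection, so $z'=z$.
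\end{proof}

Closed lifts impose linear conditions on $H_n$. The next proposition says that, to first order, these conditions force $H_n$ to be constant. For a $\gamma$-invariant form on $\wt V$, we write $\int_\gamma$ for its integral from any point $z$ to $\gamma z$.

\begin{prop}\label{LinearProp}
Assume \eqref{Normalization}, let $H\neq0$ be real or imaginary, and put $dZ=H\Phi$. Let $k$ be a holomorphic function on $\wt V$ such that:
\begin{enumerate}
\item $|dk|_\sigma/(1+u)$ is bounded;
\item $k\circ\gamma=k$ for all $\gamma\in N$;
\item $\re\int_\gamma k\,dZ\cdot v=0$ whenever $\gamma\in N$, $v\in\R^3$ and $F(\gamma)\cdot v=0$.
\end{enumerate}
Then $k$ is constant.
\end{prop}
\begin{proof}
The function $k$ descends to $S=\wt V/N$. The group $\Lambda=P(\Gamma)$, which is $\Z$ or $\Z^2$, acts on $S$ with quotient $V$. The complement in $S$ of the thick part $S_0$ is a union of half-planes, because $P_j\neq0$. By the Phragm\'en--Lindel\"of principle, a holomorphic function on $S$ which is bounded on $S_0$ and is $O((1+u)^2)$ has the same supremum on $S$ as on $S_0$.

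We first check that a bounded holomorphic function $b$ on $S$ is constant. Fix $\tau\in\Lambda$ and let $m=\sup|b\circ\tau-b|$. This supremum is approached in $S_0$, on which $\Lambda$ acts cocompactly. Since $\Lambda$ is abelian, some limit $b'$ of translates of $b$ has the property that $|b'\circ\tau-b'|$ attains the maximum $m$. Then $b'\circ\tau-b'$ is a constant of modulus $m$. As $b'$ is bounded, iterating $\tau$ shows that $m=0$. So $b$ descends to $V$, and is constant.

Each $\tau\in\Lambda$ moves the points of $S_0$ a bounded distance within $S_0$. By (1), the function $k\circ\tau-k$ is bounded on $S_0$ and is $O((1+u)^2)$. Hence it is a constant $L(\tau)$. The map $L$ is additive, and we extend it real-linearly to the span of $\Lambda$. The form $dk$ descends to $V$, and by (1) it has at most simple poles at the $a_j$. Its period around $a_j$ is $L(P_j)$.

Fix $z_0\in\wt V$ and put $I(\gamma)=\int_{z_0}^{\gamma z_0}k\,dZ$. Then
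\[
I(\gamma_j\gamma_l)=I(\gamma_j)+I(\gamma_l)+L(P_j)(P_l+iF_l).
\]
The difference $I(\gamma_j\gamma_l)-I(\gamma_l\gamma_j)$ is the integral of $k\,dZ$ over the commutator of $\gamma_j$ and $\gamma_l$. Both $P$ and $F$ vanish on commutators, so (3) gives
\begin{equation}\label{CommutatorEq}
\re\big[L(P_j)(P_l+iF_l)-L(P_l)(P_j+iF_j)\big]=0 .
\end{equation}

Suppose that $H$ is imaginary. By \eqref{Periods}, $P_1$ and $P_2$ are horizontal and independent, the $F_j$ are vertical, and $P_{j+2}=-P_j$, $F_{j+2}=F_j$ for $j=1,2$. The horizontal part of \eqref{CommutatorEq} for $(j,l)=(1,2)$ gives $\re L=0$. The vertical parts for $(1,3)$ and $(2,4)$ give $\im L=0$. So $dk$ has no poles, and it vanishes.

Suppose that $H$ is real. Then the $P_j$ are vertical and the $F_j$ are horizontal. Comparing residues gives $dk=\lambda\,dZ_3$ for some $\lambda\in\mathbb C$. Since $P_3=P_1$ and $F_3=-F_1$, equation \eqref{CommutatorEq} for $(j,l)=(1,3)$ gives $\im\lambda=0$.

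Now let $\gamma$ be the loop $\R\cup\{\infty\}$ in $V$. Along it $dZ_1$ and $dZ_3$ are real and $dZ_2$ is imaginary. The substitutions $w\mapsto1/w$ and $w\mapsto-w$ show that $\oint_\gamma dZ_1=\oint_\gamma dZ_3=0$. Thus $\gamma\in N$ and $F(\gamma)\cdot e_1=0$. The image of $\gamma$ under $X_H$ is a closed curve in a plane $\{x_2=\mathrm{const}\}$. Its tangent has the direction of $\pm(1-w^2,2w)$, which turns monotonically through one revolution. So the curve is convex, and it encloses an area $\mathcal A>0$. By (3),
\[
0=\re\int_\gamma k\,dZ_1=\lambda\oint_\gamma x_3\,dx_1=\pm\lambda\mathcal A .
\]
Hence $\lambda=0$.
\end{proof}

\section{Main Proof}
We will show that $f$ is constant for every element of $\E$. When $f$ is bounded this follows from Proposition \ref{ConstProp}, because the boundary of a bounded open set cannot lie on two lines.

\begin{prop}\label{BoundedProp}
If $X\in\E$ and $f$ is bounded, then $f$ is constant.
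\end{prop}
\begin{proof}
Suppose not, and let $K$ be the closure of the bounded open set $f(M)$. Some open quadrant $Q$ of $\mathbb C$ meets $K$. As $Q$ is connected and unbounded, it contains a boundary point of $K$. Choose $q\notin K$ so close to that point that all the points of $K$ nearest to $q$ lie in $Q$. Put $\delta=\dist(q,K)$.

For $\epsilon>0$ consider
\[
\phi_\epsilon=-\log|f-q|-\epsilon\log(1+u).
\]
The first term is bounded, so a maximizing sequence for $\phi_\epsilon$ has bounded depth. By Proposition \ref{CompactProp} there is an element $X_\epsilon\in\E$, whose function $f_\epsilon$ takes values in $K$, on which the corresponding expression attains its maximum $\sup_M\phi_\epsilon$ at a point $p_\epsilon$. As $\epsilon\to0$ we have $\sup_M\phi_\epsilon\to-\log\delta$, and hence $|f_\epsilon(p_\epsilon)-q|\to\delta$. In particular, $f_\epsilon(p_\epsilon)\neq0$ for small $\epsilon$.

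Where $u>0$, the Laplacian of the expression equals $\epsilon|\nabla u|^2/(1+u)^2$. By \eqref{fCompare} this is positive wherever $f_\epsilon\neq0$. So $p_\epsilon$ is thick for small $\epsilon$.

Apply Proposition \ref{CompactProp} again, at the points $p_\epsilon$, as $\epsilon\to0$. We obtain an element of $\E$ on which $|f-q|$ attains the positive minimum $\delta$. Its function $f$ is therefore constant, with value in $Q$. This contradicts Proposition \ref{ConstProp}.
\end{proof}

To treat unbounded $f$, we measure how far $f$ stays close to its value at a thick point. Fix a hyperbolic metric with geodesic boundary on $V_0$, so that $\wt V_0$ is a convex subset of the hyperbolic plane. The \emph{foot} of a point $z=s+iu$ in one of the half-planes is the boundary point $s$. A point of $\wt V_0$ is its own foot.

Given $o\in\wt V_0$, the \emph{standard path} from $o$ to $z$ follows the hyperbolic geodesic to the foot of $z$ and then goes vertically to $z$. It depends continuously on $z$. Let $\ell(z)$ be the hyperbolic length of the first part plus $u(z)$. The function $\ell$ is proper and $C$-Lipschitz for $\sigma$, and the standard path has $\sigma$-length at most $C\ell(z)$.

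\begin{defn}
Let $X\in\E$, let $\wt G:M\to\wt V$ be a lift of its Gauss map, and let $x$ be a thick point with $f(x)\neq0$. Put $o=\wt G(x)$. If the standard path to $z$ has a lift under $\wt G$ which starts at $x$ and avoids the zeros of $f$, let $\Psi(z)$ be its endpoint. Let $R(x)$ be the supremum of those $R$ for which $\Psi$ is defined on $\{\ell<R\}$ and satisfies there
\begin{equation}\label{ConeIneq}
|f\circ\Psi-f(x)|<\tfrac1{10}|f(x)| .
\end{equation}
\end{defn}

The domain of $\Psi$ is open and $\Psi$ is a holomorphic right inverse of $\wt G$. In particular $R(x)>0$. The number $R(x)$ is unchanged by scaling, and we put $r(x)=R(x)/|f(x)|$.

\begin{lem}\label{ConeLem}
If $R(x)=\infty$, then $f$ is constant. If $R(x)<\infty$, then $\Psi$ is defined on $\{\ell\le R(x)\}$, and equality holds in \eqref{ConeIneq} at some point with $\ell=R(x)$. In that case the set $\CC(x)=\Psi(\{\ell\le R(x)\})$ satisfies
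\begin{equation}\label{ConeBalls}
B_{r(x)/C_1}(x)\subset\CC(x)\subset B_{C_1r(x)}(x),
\end{equation}
where $C_1$ depends only on the four points.
\end{lem}
\begin{proof}
Where \eqref{ConeIneq} holds, \eqref{fCompare} shows that $\Psi$ multiplies lengths by a factor comparable to $1/|f(x)|$. Let $R\le R(x)$ be finite. By completeness, the standard paths to points with $\ell=R$ lift up to and including their endpoints. So $\Psi$ is defined on the compact set $\{\ell\le R\}$, and its image lies in $B_{CR/|f(x)|}(x)$. A path from $x$ can leave the open set $\Psi(\{\ell<R\})$ only through a point where $\ell\circ\wt G=R$. So it must first travel a distance $cR/|f(x)|$. This proves \eqref{ConeBalls}.

If $R(x)=\infty$, then the sets $\Psi(\{\ell<R\})$ exhaust $M$. So $f$ is bounded and Proposition \ref{BoundedProp} applies. If $R(x)<\infty$ and \eqref{ConeIneq} were strict on $\{\ell\le R(x)\}$, then it would hold on a larger sublevel set of $\ell$, which is impossible.
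\end{proof}

Put $\kappa=1/(2C_1)$. The next proposition is the main step. It says that $\CC(x)$ can only end near a place where the scale of the surface is much smaller.

\begin{prop}\label{KeyProp}
There is a constant $C_2$, depending only on the four points, with the following property. Let $X\in\E$ and let $x$ be a thick point with $f(x)\neq0$ and $R(x)<\infty$. Then there is a thick point $x'$ with
\[
|f(x')|\ge2|f(x)|\qquad\text{and}\qquad\dist(x',\CC(x))\le\kappa\,r(x)+\frac{C_2}{|f(x)|}.
\]
\end{prop}
\begin{proof}
Suppose not. After scaling, there are $X_n\in\E$ and thick points $x_n$ with $|f_n(x_n)|=1$ and $R_n=R(x_n)<\infty$, such that $|f_n|<2$ at all thick points within distance $\kappa R_n+n$ of $\CC_n=\CC(x_n)$. We identify $\CC_n$ with $\{\ell\le R_n\}$ by means of $\Psi$. On this set the induced metric is uniformly comparable to $\sigma$. By Lemma \ref{ConeLem} there are points $z_n^*$ with
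\begin{equation}\label{BadPoint}
\ell(z_n^*)=R_n\qquad\text{and}\qquad|f_n(z_n^*)-f_n(x_n)|=\tfrac1{10}.
\end{equation}
We will contradict \eqref{BadPoint}, passing to subsequences as needed.

\emph{Step 1: with $\delta_n=(\kappa R_n+n)/10$, we have $|f_n|\le C$ within distance $\delta_n$ of $\CC_n$.}
Let $\dist(p,\CC_n)\le\delta_n$. We may assume that $u(p)>0$, and we take $d$ and $q$ from Lemma \ref{ThinLem}. If $d\le2\delta_n$, then $q$ is within $5\delta_n$ of $\CC_n$. So $|f_n(p)|\le C|f_n(q)|\le2C$. If $d>2\delta_n$, then some $p'\in\CC_n$ is within $d/2$ of $p$. So $u(p)\le3u(p')\le3R_n$, and $|f_n(p)|\le CR_n/d\le C/\kappa$.

\emph{Step 2: if $y_n\in\CC_n$ have bounded depth, then $f_n-f_n(y_n)\to0$ uniformly on balls of any fixed radius about $y_n$.}
By Step 1 and Proposition \ref{CompactProp}, the surfaces based at $y_n$ subconverge to an element of $\E$ with bounded $f$. By Proposition \ref{BoundedProp} this $f$ is constant, which proves the claim. Taking $y_n=x_n$ and using \eqref{ConeBalls} and \eqref{BadPoint}, we see that $R_n\to\infty$.

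\emph{Step 3: with $d=R_n-\ell$, there is a constant $C'$, independent of $n$, such that}
\begin{equation}\label{DecayEq}
|df_n|_\sigma\le C'\,\frac{1+u}{d^2}\qquad\text{on }\CC_n .
\end{equation}
Let $z_n$ maximize $|df_n|_\sigma\,d^2/(1+u)$ on $\CC_n$, and suppose that the maxima tend to infinity. Write $d_n=d(z_n)$ and $u_n=u(z_n)$. By Step 1 and the interior gradient estimate, $|df_n|_\sigma\le C$ on $\CC_n$. Hence $d_n\to\infty$.

The $\sigma$-ball of radius $cd_n$ about $z_n$ lies in $\CC_n$. If $u_n/d_n$ were bounded below, Cauchy's estimate in the half-plane would bound $d_n|df_n|_\sigma(z_n)$, and the maxima would be bounded. Hence $u_n/d_n\to0$. By the choice of $z_n$, on $\sigma$-balls of radius $o(d_n)$ about $z_n$ we have
\begin{equation}\label{GrowthEq}
|df_n|_\sigma\le(1+o(1))\,\frac{1+u}{1+u_n}\,|df_n|_\sigma(z_n).
\end{equation}

Suppose first that $u_n\to\infty$. Translate the coordinate of the half-plane so that $z_n=iu_n$. By \eqref{GrowthEq}, the functions $f_n'(u_n\zeta)/f_n'(iu_n)$ subconverge on the upper half-plane to a holomorphic function $\phi$ with $\phi(i)=1$ and $|\phi|\le\im\zeta$. By Schwarz reflection $\phi\equiv0$, a contradiction.

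Suppose next that $u_n$ is bounded. After applying deck transformations we may assume that $z_n\to z_\infty$ in $\wt V$. We then have sheets $X_n\circ\Psi=\re\int H_n\Phi$, with $H_n=1/f_n$, defined on an exhaustion of $\wt V$. By Step 2, $H_n\to H$ locally uniformly, where $H\neq 0$ is a constant and $X_H\in\E$. By Proposition \ref{ConstProp}, \eqref{Normalization} holds and $H$ is real or imaginary. Put $\epsilon_n=|dH_n|_\sigma(z_n)>0$ and define $k_n$ by
\[
H_n=H_n(z_n)+\epsilon_nHk_n .
\]
By \eqref{GrowthEq}, the $k_n$ subconverge to a holomorphic function $k$ on $\wt V$ with $|dk|_\sigma/(1+u)$ bounded and $dk(z_\infty)\neq0$.

Let $\gamma\in N$. By Proposition \ref{ClosedLiftProp}, on any compact set and for large $n$, the $n$-th sheet is $\gamma$-invariant. So $H_n\circ\gamma=H_n$ there, and $\re\int_\gamma H_n\Phi=0$. The first identity gives $k\circ\gamma=k$. If $F(\gamma)\cdot v=0$, then $\int_\gamma\Phi\cdot v=0$, and the second identity gives $\re\int_\gamma k_nH\Phi\cdot v=0$. Thus $k$ satisfies the hypotheses of Proposition \ref{LinearProp} and is constant. This contradiction proves \eqref{DecayEq}.

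Integrating \eqref{DecayEq} along the standard path gives
\begin{equation}\label{ThickEq}
|f_n(y)-f_n(x_n)|\le\frac{CC'}{d(y)}\qquad\text{for thick }y\in\CC_n\text{ with }d(y)>0.
\end{equation}

\emph{Step 4: conclusion.}
Put $t_n=u(z_n^*)$. Suppose first that $t_n$ is bounded. Fix $D>20CC'+\sup t_n$, and let $y_n$ be the point of the standard path to $z_n^*$ with $d(y_n)=D$. It is thick and lies at bounded distance from $z_n^*$. By \eqref{ThickEq} and Step 2, $|f_n(z_n^*)-f_n(x_n)|\le\frac1{20}+o(1)$. This contradicts \eqref{BadPoint}.

Suppose instead that $t_n\to\infty$. Translate the coordinate of the half-plane so that $z_n^*=it_n$. Its foot $\zeta=0$ has $d=t_n$, and more generally
\[
d(s+iu)\ge t_n-C|s|-u .
\]
So the functions $\phi_n(\zeta)=f_n(t_n\zeta)-f_n(x_n)$ are defined on the triangle $\mathcal T=\{u\ge0,\ C|s|+u<1\}$, whose apex is $i$. By \eqref{ThickEq} and \eqref{DecayEq},
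\[
\phi_n(0)\to0\qquad\text{and}\qquad|\phi_n'(s+iu)|\le C'\,\frac{t_n^{-1}+u}{(1-C|s|-u)^2}.
\]
The derivative of any limit vanishes along the base of $\mathcal T$, and so vanishes identically. Hence $\phi_n\to0$ locally uniformly on $\mathcal T$.

It remains to reach the apex. Since $\delta_n\ge\kappa t_n/10$, Step 1 shows that $|f_n|\le C$, and hence $|\nabla u|\le C$, on a ball of radius $ct_n$ about $z_n^*$. Let $\psi_n$ be the map of Lemma \ref{ThinLem} centered at $z_n^*$. As $u(z_n^*)=t_n$, this map is defined on a disk $\{|\xi|<c_0t_n\}$ on which $|f_n\circ\psi_n|\le C$, with $c_0>0$ fixed.

Fix a small $\beta>0$ and let $p_n\in\CC_n$ be the point $\zeta=i(1-\beta)t_n$. It is within $C\beta t_n$ of $z_n^*$, so $p_n=\psi_n(\xi_n)$ with $|\xi_n|\le c_0t_n/2$. We have just shown that $f_n-f_n(x_n)\to0$ uniformly on a ball about $p_n$ whose radius is a fixed multiple of $t_n$. Therefore the bounded holomorphic functions
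\[
\xi\mapsto f_n(\psi_n(t_n\xi))-f_n(x_n),\qquad|\xi|<c_0,
\]
tend to zero on an open set. By Vitali's theorem they tend to zero at $\xi=0$. This contradicts \eqref{BadPoint}.
\end{proof}

\section{Complete Surfaces}
We now use completeness to rule out the abrupt changes of scale found in Proposition \ref{KeyProp}.

\begin{prop}\label{ClassifyProp}
Every non-flat $X\in\E$ covers a Scherk surface, and the four omitted points form two antipodal pairs.
\end{prop}
\begin{proof}
By Proposition \ref{ConstProp}, it is enough to show that $f$ is constant. Suppose that it is not. By Lemma \ref{ThinLem} there is a thick point $x_0$ with $f(x_0)\neq0$, and we scale so that $|f(x_0)|=1$. By Lemma \ref{ConeLem}, $R(x)$ is finite wherever it is defined. So Proposition \ref{KeyProp} gives thick points $x_j$ with
\[
|f(x_{j+1})|\ge2|f(x_j)|\qquad\text{and}\qquad\dist(x_{j+1},\CC(x_j))\le\kappa\,r(x_j)+C_22^{-j}.
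\]

We have $|f|\le\frac{11}{10}|f(x_j)|$ on $\CC(x_j)$ and $|f|\ge\frac{18}{10}|f(x_j)|$ on $\CC(x_{j+1})$. Hence these two sets are disjoint. By \eqref{ConeBalls},
\[
r(x_{j+1})\le C_1\dist(x_{j+1},\CC(x_j))\le\tfrac12r(x_j)+C_1C_22^{-j}.
\]
Thus $\sum r(x_j)<\infty$. Using \eqref{ConeBalls} again,
\[
\sum_j\dist(x_j,x_{j+1})\le\sum_j\big((C_1+\kappa)\,r(x_j)+C_22^{-j}\big)<\infty .
\]
Since $M$ is complete, the $x_j$ converge. This is impossible, as $|f(x_j)|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Choose four omitted points. The universal cover of $\Sigma$ is a non-flat element of $\E$. By Proposition \ref{ClassifyProp}, its image is a Scherk surface.
\end{proof}

The same proof applies to the universal cover of a non-orientable surface. As Scherk's surfaces are orientable, the normal lines of a complete, embedded, non-orientable minimal surface omit at most one point of $\mathbb{RP}^2$.

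\begin{proof}[Proof of Theorem \ref{CurvThm}]
Suppose not. Then there are surfaces $\Sigma_n$ and compact intrinsic balls $B_n\subset\Sigma_n$ on which the maximum of $|A|\dist(\cdot,\partial B_n)$ tends to infinity. Rescale so that $|A|=1$ at a point where the maximum is attained. Then $|A|\le2$ on balls about these points whose radii tend to infinity.

As in Proposition \ref{CompactProp}, a subsequence converges to a complete, simply connected, weakly embedded minimal immersion, which is not flat. By Hurwitz's theorem, its Gauss map omits $a_1,\dots,a_4$. Proposition \ref{ClassifyProp} now shows that these points form two antipodal pairs, contrary to the hypothesis.
\end{proof}

\appendix
\section{Examples}\label{ExampleApp}
\subsection{Immersed surfaces omitting four points}
For any four points, the immersions $X_H$ are Voss's examples \cite{Vo}. More generally, $\wt V$ is conformally a disk, so it carries an infinite-dimensional family of holomorphic functions $H$ with $|H|\ge1$. For each of them, $\re\int H\Phi$ is a complete minimal immersion whose Gauss map has image $V$. So Theorem \ref{MainThm} fails for immersed surfaces. Dilations of these examples show that Theorem \ref{CurvThm} fails as well.

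\subsection{An embedded surface omitting three points}
Karcher's symmetric saddle tower with six ends \cite{Ka} is properly embedded and singly periodic. Its quotient is the sphere punctured at the solutions of $w^6=-1$, and its Gauss map is $w\mapsto w^2$. Both preimages of each cube root of $-1$ are punctures, and every other value is attained. So the Gauss map omits exactly three points.

\section{Stability Theorem of do Carmo--Peng and Fischer-Colbrie--Schoen}
We used the following result from \cite{dCP,FCS}.

\begin{thm}\label{StableThm}
A complete, connected, oriented, stable minimal immersion into $\R^3$ is flat. Equivalently, on a non-flat one, every sufficiently large compact domain has a negative first Dirichlet eigenvalue for $-\Delta-|A|^2$.
\end{thm}

\end{document}
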